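\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FPA}{\mathsf{FPA}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\PoA}{\mathsf{PoA}}
\newcommand{\Loss}{\mathsf{Loss}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{First Price Auction is $1-\eps_n$ Efficient with $n$ Bidders\\ and $1-\Theta(1/k)$ Efficient with $k$ Units}
\author{Claude}
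\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, in closed form, the {\sf PoA} of {\sf First Price Auctions} with $n$ independent bidders for every $n$. It decreases from $0.8925$ at $n=2$ to the bound $1-1/e^2\approx0.8647$ of Jin and Lu. With $k$ units, we prove that the {\sf PoA} is at least $1-1/e^2$ for every $k$, improving on $1-1/e$, and that it equals $1-\Theta(1/k)$. The bound $1-1/e^2$ fails for matroids.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Vickrey \cite{V61} already saw that a first-price auction among asymmetric bidders may sell to someone who does not value the item most. It took sixty years to learn how much can be lost. Jin and Lu \cite{JL23a} proved that, with independent values, the answer is a $1/e^2$ fraction of the optimal welfare. Their worst case has one item and unboundedly many bidders. This paper asks what happens when the number of bidders is fixed, and when several units are on sale.

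The auction sells $k\ge1$ identical units to $n>k$ bidders, each of whom wants one unit. The $k$ highest sealed bids win, and every winner pays his or her own bid. A small example shows where inefficiency comes from.

\begin{example}
\label{exp:intro}
Let $n=2$ and $k=1$. Alice has value $1$ and draws her bid from the CDF $H(b)=\frac{2b}{1-b}$ on $[0,\frac13]$. With probability $\frac23$, Bob has value $0$ and bids $0$. Otherwise his bid $b$ follows $H$ and his value is $2b-b^2$. A bid $b\in(0,\frac13]$ wins for Alice with probability $\frac{2}{3(1-b)}$, so she is indifferent among these bids. Bob's bid maximizes $(v-b)H(b)$ at each of his values $v$. So neither wants to deviate. Yet Bob, whose value is at most $\frac59$, wins with probability $\frac16$.
\end{example}

Formally, the values $v_i\ge0$ are independent and have finite means. Bidder $i$ submits a possibly random bid $b_i\ge0$ that depends only on $v_i$. Ties are broken by an arbitrary, possibly random, rule that sees only the bids. Let $x_i(b)$ be the probability that $i$ wins by bidding $b$.

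\begin{definition}[Equilibria]
The strategies form a {\sf Bayesian Nash Equilibrium} if, for every $i$, almost surely $(v_i-b_i)\,x_i(b_i)\ge(v_i-b)\,x_i(b)$ for all $b\ge0$.
\end{definition}

Write $v_{(1)}\ge\dots\ge v_{(n)}$ for the sorted values. The optimal welfare is $\OPT=\E[v_{(1)}+\dots+v_{(k)}]$, and the auction welfare $\FPA$ is the expected total value of the winners. We compare them using the measure of Koutsoupias and Papadimitriou \cite{KP99}.

\begin{definition}[{\sf Price of Anarchy}]
$\PoA(n,k)$ is the infimum of $\FPA/\OPT$ over all $n$-bidder, $k$-unit instances with $\OPT>0$, all tie-breaking rules and all equilibria. Also, $\PoA(\infty,k):=\inf_n\PoA(n,k)$.
\end{definition}

For one item, Syrgkanis and Tardos \cite{ST13} proved a lower bound of $1-1/e$, and Hoy, Taggart and Wang \cite{HTW18} raised it to $0.743$. Hartline, Hoy and Taggart \cite{HHT14} found an instance of ratio $0.869$. Jin and Lu then showed that $\PoA(\infty,1)=1-1/e^2$ \cite{JL23a}, and that the Price of Stability is the same \cite{JL23b}. Their theorem has since been applied to procurement \cite{PC26} and to nearly independent values \cite{TEA26}. To our knowledge, $\PoA(n,1)$ was not known for any $n\ge2$.

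For $k\ge2$, the best guarantee we know of that covers all instances is $1-1/e$ \cite{ST13,HHT14}. Swinkels \cite{S99,S01} proved that large markets are asymptotically efficient under regularity assumptions. Hartline, Shah and vonAllmen \cite{HSV26} recently proved limit results as $k\to\infty$, also for approximate equilibria, when the values are bounded and satisfy a density lower bound. They note that the analysis of Jin and Lu is hard to extend to several units.

We settle the single-item problem for every $n$. For several units we find the worst case over $k$ and the rate of convergence in $k$.

\begin{theorem}[Tight $\PoA$ for $n$ bidders]
\label{thm:n}
For every $n\ge2$ we have $\PoA(n,1)=1-\eps_n$, where
\[
\eps_2=(\sqrt2-1)^3\,e^{\sqrt2-1},
\qquad
\eps_n=\Bigg[\Big(1+\sqrt{\tfrac{n}{n-1}}\Big)\Big(\frac{\sqrt{n-1}}{1+\sqrt n}\Big)^{(n-1)^{3/2}}\Bigg]^{\frac{2}{n-2}}\quad(n\ge3).
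\]
The sequence $\eps_n$ is strictly increasing and tends to $1/e^2$.
\end{theorem}

\begin{center}
\begin{tabular}{c|cccccc}
$n$ & $2$ & $3$ & $4$ & $5$ & $10$ & $\infty$\\ \hline
$\PoA(n,1)$ & $0.8925$ & $0.8806$ & $0.8759$ & $0.8733$ & $0.8687$ & $0.8647$
\end{tabular}
\end{center}

\begin{theorem}[$\PoA$ for $k$ units]
\label{thm:k}
For every $k\ge1$,
\[
1-\min\Big\{\frac1{e^2},\,\frac6k\Big\}\;\le\;\PoA(\infty,k)\;\le\;1-\frac{4}{27(k+1)}.
\]
In addition, every equilibrium satisfies $\OPT-\FPA\le6\,\E[v_{(k)}]$.
\end{theorem}

Each theorem contains the guarantee of \cite{JL23a}, and neither uses it. Both allow arbitrary value distributions, mixed strategies and overbidding. By Theorem~\ref{thm:k}, a single item is the worst case, and however large the supply is, the loss is at most the expected value of six marginal units.

The bound $1-1/e$ extends to every matroid constraint on the set of winners \cite{HHT14}, so one may hope that $1-1/e^2$ does too. It does not.

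\begin{proposition}[Matroids]
\label{prop:matroid}
Some four-bidder winner-pays-bid auction on a rank-two matroid, with independent values, has an equilibrium with $\FPA/\OPT=(2+\sqrt2)/4\approx0.8536<1-1/e^2$.
\end{proposition}

We do not determine the exact value of $\PoA(\infty,k)$ for $k\ge2$, nor the exact bound for matroids. We also leave open whether $1-1/e^2$ holds for position auctions.

\subsection{Technical overview}

We bound $\Loss:=\OPT-\FPA$ directly, by integrating over the lowest winning bid $t$.

\subsection*{Charging the loss to one value (Sections~\ref{sec:cert} and \ref{sub:n})}

Consider one item. Let $F$ be the CDF of the highest bid, and let $M$ be the highest value among the losers. The winner did not want to bid less, so his value is well above $t$ unless the competition at $t$ is dense. The bidder with value $M$ did not want to bid more, so the competition she faces is not dense. These two facts bound the density of the loss at $t$ by $F\cdot\Phi\big((M-t)^+F'/F\big)$, for an explicit nondecreasing function $\Phi$.

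Since $\Phi$ is nondecreasing, we may replace $M$ by $v_{(1)}$, which does not depend on $t$. For a fixed $v_{(1)}$, the density is then at most the derivative of $F\cdot V$, where $V$ is an explicit function bounded by $\eps_nv_{(1)}$. Integrating gives the lower bound of Theorem~\ref{thm:n}.

\subsection*{Ironing and resampling (Sections~\ref{sec:structure} and \ref{sub:k})}

Two obstacles appear with $k$ units. First, we no longer know that the bid-to-value mappings are monotone, so we iron the distributions of the threshold bids. Second, only the $k$ highest values may be charged, and their identity is correlated with the threshold. We remove this correlation by resampling every bidder who bids at least $t$. The same function $V$ then charges each of the $k$ highest values a $1/e^2$ fraction.

\subsection*{Large supply (Section~\ref{sub:rate})}

A bidder's loss is at most a product of two factors. One is her margin times her probability of losing. The other measures how much her own bid moves the threshold. A counting argument shows that these products sum to at most $6$ per unit length of the bid axis. The relevant part of the axis has length at most $\E[v_{(k)}]$.

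\subsection*{Comparison with previous techniques}

The smoothness framework \cite{ST13,HHT14} does not use independence, and it stops at $1-1/e$. Hoy, Taggart and Wang \cite{HTW18} went further by comparing the actual winner with the bidder of highest value, as we do. Jin and Lu \cite{JL23a} transform an arbitrary instance into the worst one through a sequence of reductions. These reductions split bidders into infinitely many small ones, so they do not preserve $n$, and they are specific to one item.

We take from \cite{JL23a} the idea of working with bid distributions and bid-to-value mappings. Our single-item instance has the shape found in \cite{HHT14,JL23a}: one strong bidder against identical weak ones. In place of the reductions we use a verification argument of Hamilton--Jacobi type, applied to every instance at once. Ironing goes back to Myerson \cite{M81}. Spreading the atoms of bid distributions over intervals, which we do in Lemma~\ref{lem:count}, also appears in \cite{HSV26}.

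\section{Structural Results}
\label{sec:structure}

Fix an instance and an equilibrium. We use the following notation throughout.
\begin{itemize}
\item $B_i$ is the CDF of $b_i$, and $N(t)$ is the number of bids strictly above $t$. The counts $N_{-i}(t)$ and $N_{-i,l}(t)$ omit the indicated bidders.
\item $T$ is the $k$-th highest bid, with CDF $F(t)=\Pr[N(t)\le k-1]$. The infimum and supremum of its support are $\gamma$ and $\lambda$.
\item $\tau_i$ is the $k$-th highest bid of the bidders other than $i$, with CDF $F_i(t)=\Pr[N_{-i}(t)\le k-1]$.
\item $u_i(v):=\max_{b\ge0}(v-b)F_i(b)$. The maximum exists because $F_i$ is upper semicontinuous.
\end{itemize}
Conditioning on whether $b_i>t$ gives
\begin{equation}
\label{eq:FFi}
F=F_i-(1-B_i)\Pr[N_{-i}=k-1],\qquad\text{and hence}\qquad B_iF_i\le F\le F_i.
\end{equation}

\subsection{Bayesian Nash Equilibria}

The first lemma extends familiar single-item facts (cf.\ \cite[Section~2]{JL23a}) to $k$ units.

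\begin{lemma}[Equilibrium bids]
\label{lem:basic}
Almost surely, the following hold for every bidder $i$.
\begin{enumerate}
\item If $v_i\le\gamma$, then $b_i\le\gamma$.
\item If $v_i>\gamma$, then $\gamma\le b_i<v_i$, both $B_i(b_i)$ and $F(b_i)$ are positive, and $(v_i-b_i)F_i(b_i)=u_i(v_i)$.
\item If $i$ wins, then $v_i\ge b_i\ge\gamma$. If $v_i>\gamma$, then $i$ wins exactly when $\tau_i\le b_i$.
\end{enumerate}
Call a value--bid pair $(v,b)$ \emph{typical} for $i$ if it satisfies Items~1 and~2. If $(v,b)$ and $(v',b')$ are typical for $i$, with $b<b'$ and $b'>\gamma$, then $v\le v'$.
\end{lemma}

\begin{proof}
We have $F_i(b-)\le x_i(b)\le F_i(b)$, and $F_i$ is right-continuous. So the equilibrium utility at value $v$ is $u_i(v)\ge0$. Any bid above $\gamma$ wins with positive probability, which gives Item~1. A winner has $b_i\ge T\ge\gamma$ and $x_i(b_i)>0$ almost surely, so $v_i\ge b_i$.

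If $v_i>\gamma$, then $u_i(v_i)>0$. Hence $b_i<v_i$ and $x_i(b_i)=F_i(b_i)>0$. Winning implies $\tau_i\le b_i$, and these two events have the same conditional probability, so they coincide almost surely. Also $B_i(b_i)>0$ almost surely. Then \eqref{eq:FFi} gives $F(b_i)>0$, and so $b_i\ge\gamma$.

For the last claim, $v'>\gamma$ by Item~1, so we may assume $v>\gamma$. Adding the two optimality conditions gives $(v'-v)(F_i(b')-F_i(b))\ge0$. Moreover $F_i(b')>F_i(b)$, since otherwise value $v'$ would prefer $b$.
\end{proof}

\begin{definition}[Resampled values]
For each bidder $l$, take an infinite sequence of independent copies of $(v_l,b_l)$, of which the first is the actual pair. For $t>\gamma$, let $v_l^t$ be the value of the first copy whose bid is below $t$, or $0$ if there is none. Write $v^t=(v_l^t)_l$.
\end{definition}

\begin{lemma}[Resampling]
\label{lem:resample}
The following hold.
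\begin{enumerate}
\item Almost surely, $v_l^t\le v_l^{t'}\le v_l$ whenever $\gamma<t<t'$.
\item If $B_l(t-)>0$, then $v_l^t$ has the law of $v_l$ conditioned on $b_l<t$. The vector $v^t$ has independent coordinates and is independent of the truncated bids $(b_l\one[b_l\ge t])_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}, a copy that bids at least $t$ has a value at least that of any copy that bids below $t$. This gives Item~1. For Item~2, if $b_l<t$ then $v_l^t=v_l$. Given any $b_l\ge t$, the value $v_l^t$ comes from fresh copies. It has the same conditional law in both cases.
\end{proof}

\subsection{Counting the high bids}

For an integer random variable $Z$, let $L(Z)$, $m(Z)$ and $R(Z)$ be the probabilities that $Z$ is below, equal to and above $k-1$. When $m(Z)>0$, define
\[
s(Z):=\frac{m}{(L+m)(R+m)}=\Big(1+\frac{LR}{m}\Big)^{-1}\le1.
\]
A sum of independent Bernoulli variables has an interval as its support, and its distribution is log-concave by Newton's inequalities. Item~1 below is a standard comparison for order statistics (cf.\ \cite{BEP94}).

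\begin{lemma}[Adding a bidder]
\label{lem:bern}
Let $Z$ be a sum of independent Bernoulli variables, and let $Z_p$ be $Z$ plus an independent $\mathrm{Bernoulli}(p)$ variable.
\begin{enumerate}
\item The ratio $\Pr[Z_p=k-1]/\Pr[Z_p\le k-1]$ is nondecreasing in $p$ wherever it is defined.
\item If $m(Z)$ and $m(Z_p)$ are positive, then $s(Z_p)\le2s(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $L,m,R$ for $Z$, write $L_p,m_p,R_p$ for $Z_p$, and let $z_j=\Pr[Z=j]$ and $m^-=z_{k-2}$. Then
\[
L_p=L-pm^-,\qquad m_p=(1-p)m+pm^-,\qquad R_p=R+pm.
\]
Log-concavity gives $z_jz_l\ge z_{j-1}z_{l+1}$ for $j\le l$. Summing such inequalities yields
\[
m^-(L+m)\ge mL\qquad\text{and}\qquad m(R+m)\ge m^-R.
\]
The derivative of $m_p/(L_p+m_p)$ has the sign of $m^-(L+m)-mL$, which proves Item~1. The second inequality gives $R/m\le R_p/m_p$. Since $L\le L_p+m_p$, we get $LR/m\le L_pR_p/m_p+1$. Thus $1/s(Z)\le1/s(Z_p)+1\le2/s(Z_p)$.
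\end{proof}

\subsection{The ironed bid-to-value mapping}

For a CDF $G$ on $[0,\infty)$, define
\[
u_G(w):=\max_{b\ge0}\,(w-b)G(b),\qquad \overline G(t):=\inf_{w>t}\frac{u_G(w)}{w-t}.
\]
We call $\overline G$ the \emph{ironed} version of $G$.

\begin{lemma}[Ironing]
\label{lem:iron}
Let $g$ be the infimum of the support of $G$.
\begin{enumerate}
\item $\overline G$ is a CDF, $\overline G\ge G$, and $\overline G$ vanishes below $g$. If $G(t)<1$, then $\overline G(t)<1$.
\item $1/\overline G$ is convex where it is finite. Hence $\overline G$ is locally Lipschitz on $(g,\infty)$.
\item Suppose that $(w-\beta)G(\beta)=u_G(w)>0$. Then $\overline G(\beta)=G(\beta)$, and $(w-t)\overline G(t)$ is nondecreasing on $(g,\beta]$ and nonincreasing on $[\beta,w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Item 1.} Clearly $\overline G\ge G$, and letting $w\to\infty$ gives $\overline G\le1$. Extend each function $u_G(w)/(w-t)$ by $+\infty$ on $t\ge w$. Then $\overline G$ is an infimum of nondecreasing upper semicontinuous functions, so it is nondecreasing and right-continuous. For $t<g$, any $w\in(t,g)$ shows that $\overline G(t)=0$. If $G(t)<1$, pick $t'>t$ with $G(t')<1$. For large $w$ we have $u_G(w)\le\max\{wG(t'),w-t'\}<w-t$.

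\textbf{Item 2.} Where it is finite, $1/\overline G(t)=\sup_{w>g}(w-t)/u_G(w)$ is a supremum of affine functions.

\textbf{Item 3.} By Item~2, the positive superlevel sets of $(w-t)\overline G(t)$ are intervals. This function is at most $u_G(w)$, with equality at $\beta$.
\end{proof}

We will also use the following comparison. Let $G\le\widetilde G$ be nondecreasing and right-continuous on $[b,\infty)$ with $G(b)=\widetilde G(b)$, and let $h\ge0$ be nonincreasing. Integrating over the level sets of $h$ gives
\begin{equation}
\label{eq:compare}
\int_{(b,\infty)}h\dd G\le\int_{(b,\infty)}h\dd\widetilde G.
\end{equation}

\begin{definition}[Bid-to-value mapping]
Let $\psi(\gamma):=\gamma$. For $t>\gamma$, let $\bar r(t):=\overline F'(t)/\overline F(t)$, using the left derivative, and let $\psi(t):=t+1/\bar r(t)\in(t,\infty]$.
\end{definition}

The number $\psi(t)$ is the zero of the left tangent to $1/\overline F$ at $t$. Since $1/\overline F$ is positive, convex and nonincreasing, $\psi$ is nondecreasing.

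\begin{lemma}[Winners]
\label{lem:winners}
Almost surely, every winner has value at least $\psi(T)$. Moreover, $\lambda\le\E[v_{(k)}]$.
\end{lemma}

\begin{proof}
By \eqref{eq:FFi},
\[
\frac{F}{F_j}=1-(1-B_j)\,\frac{\Pr[N_{-j}=k-1]}{\Pr[N_{-j}\le k-1]}.
\]
By Item~1 of Lemma~\ref{lem:bern}, this ratio is nondecreasing in $t$ where $F_j>0$. Let $(v,b)$ be typical for $j$ with $b>\gamma$. Since $b$ maximizes $(v-t)F_j(t)$, we get $(v-t)F(t)\le(v-b)F(b)$ for all $t<b$. So $(v-t)F(t)$ has a maximizer $\beta\ge b$. By Item~3 of Lemma~\ref{lem:iron}, $(v-t)\overline F(t)$ has a nonnegative left derivative at $b$, which says that $v\ge\psi(b)$. A winner who bids $\gamma$ has value at least $\gamma=\psi(\gamma)$. Every winner bids at least $T$, so the first claim follows.

In particular, $v_{(k)}\ge\psi(T)$. Since $F\le\overline F$ and $\psi$ is nondecreasing, $\E[\psi(T)]\ge\int\psi\dd\overline F$. On $(\gamma,\lambda)$ we have $\overline F<1$, and so $\overline F'>0$ by the convexity of $1/\overline F$. There $\psi\overline F'=(t\overline F)'$. Adding the atom at $\gamma$ gives $\int\psi\dd\overline F\ge\lambda$.
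\end{proof}

The inequality $B_iF_i\le F$ survives ironing in the following form.

\begin{lemma}[Domination]
\label{lem:dom}
If bidder $i$ has a typical pair $(v,b)$ with $v>\gamma$ and $b<t$, then $B_i(t-)\,\overline{F_i}(t)\le\overline F(t)$.
\end{lemma}

\begin{proof}
Take any such pair and any $w>t$. If $w\ge v$, then $(w-t')F_i(t')$ has a maximizer $t'\ge b$. As $B_i(b)F_i\le F$ on $[b,\infty)$, this gives
\[
B_i(b)\,\overline{F_i}(t)\le\frac{B_i(b)\,u_i(w)}{w-t}\le\frac{u_F(w)}{w-t}.
\]
If $w<v$, then
\[
B_i(b)\,\overline{F_i}(t)\le B_i(b)F_i(b)\,\frac{v-b}{v-t}\le F(b)\,\frac{w-b}{w-t}\le\frac{u_F(w)}{w-t}.
\]
Hence $B_i(b)\overline{F_i}(t)\le\overline F(t)$. Let $c$ be the supremum of $B_i(b)$ over all such pairs. Values at most $\gamma$ bid at most $\gamma$, so $b_i<t$ implies $B_i(b_i)\le c$ almost surely. Therefore $B_i(t-)\le\Pr[B_i(b_i)\le c]\le c$.
\end{proof}

\subsection{The single-item case}

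For $k=1$ no ironing is needed. This is the monotonicity of bid-to-value mappings from \cite[Section~2.2]{JL23a}. We give a proof that assumes no smoothness.

\begin{lemma}[Convexity]
\label{lem:convex}
If $k=1$, then $1/F$ and every $1/F_i$ are convex on $(\gamma,\infty)$. Consequently every $B_i$ is locally Lipschitz there.
\end{lemma}

\begin{proof}
Here $F=\prod_lB_l$ and $F_i=F/B_i$. If $(v,b)$ is typical for $i$ and $b\ge t_0>\gamma$, then
\begin{equation}
\label{eq:margin}
v-b\ge u_i(v)\ge u_i(t_0)>0.
\end{equation}

\step{Continuity.} Suppose that $B_j$ has an atom at $t>\gamma$. No other bidder has an atom there, since otherwise Item~3 of Lemma~\ref{lem:basic} would give two winners with positive probability. So $F_j$ is continuous at $t$. The optimality of the bid $t$ forces $F_j(t')<F_j(t)$ for all $t'<t$. Hence some $l\ne j$ has typical pairs $(v,b)$ with $b<t$ and $b\to t$. They satisfy $(v-t)F_l(t)\le(v-b)F_l(b)$, so \eqref{eq:margin} gives $F_l(t)\le F_l(t-)$. This contradicts the jump of $B_j$. Thus all $B_j$ are continuous on $(\gamma,\infty)$.

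\step{Supporting lines.} Fix $t>\gamma$, and let $S$ be the set of bidders whose bid support contains $t$. For $i\in S$, take typical pairs $(v,b)$ with $b\to t$. They satisfy $F_i(b)/F_i(t')\ge1-(t'-b)/(v-b)$ for all $t'>\gamma$. By \eqref{eq:margin}, a subsequence yields a constant $c_i\in[0,\infty)$ with
\begin{equation}
\label{eq:support}
F_i(t)/F_i(t+h)\ge1-c_ih\qquad\text{whenever }t+h>\gamma.
\end{equation}
Also $|S|\ne1$. Indeed, if $S=\{i\}$, then $F_i$ is constant near $t$, and $i$ would lower her bids near $t$.

\step{Convexity.} A continuous function $f$ on an open interval is convex if, at every $t$,
\begin{equation}
\label{eq:schwarz}
\liminf_{h\downarrow0}\frac{f(t+h)+f(t-h)-2f(t)}{h^2}\ge0.
\end{equation}
(Otherwise, for some $\delta>0$, the function $f(t)+\delta t^2$ minus an affine function has an interior maximum, where \eqref{eq:schwarz} fails.) We check this for $f=1/F$. If $S=\emptyset$, then $f$ is constant near $t$. Otherwise let $d=|S|-1\ge1$. Near $t$, the product $\prod_{i\in S}F_i$ is a constant multiple of $F^d$. So for small $|h|$,
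\[
f(t+h)/f(t)\ge g(h):=\prod_{i\in S}(1-c_ih)^{1/d}.
\]
With $C=\sum_{i\in S}c_i/d$, we have $g(0)=1$, $g'(0)=-C$ and $g''(0)=C^2-\sum_{i\in S}c_i^2/d$. If every $c_i\le C$, then $g''(0)\ge0$ and \eqref{eq:schwarz} holds. If some $c_i>C$, then for $h>0$ we have $f(t-h)/f(t)\ge F_i(t)/F_i(t-h)\ge1+c_ih$. Since $f(t+h)/f(t)\ge1-Ch-O(h^2)$, condition \eqref{eq:schwarz} holds again. So $1/F$ is convex.

The function $1/F_i$ satisfies \eqref{eq:schwarz} on the support of $B_i$ by \eqref{eq:support}. Off that support it is locally a multiple of $1/F$. So it is convex too. Finally, $\ln F$ is locally Lipschitz, and its increments dominate those of each $\ln B_i$.
\end{proof}

\section{A Certificate for the Welfare Loss}
\label{sec:cert}

This section does not refer to the auction. Fix a parameter $a\in[0,1]$. We will take $a=\frac1{n-1}$ for $n$ bidders and $a=0$ for $k$ units. Define
\[
q(\theta):=1-2\theta-a\theta^2,\qquad\theta_a:=\frac1{1+\sqrt{1+a}}\le\frac12,\qquad\Phi_a(z):=\min_{0\le\theta\le\theta_a}\big(q(\theta)+\theta^2z\big)\quad(z\ge0).
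\]
The number $\theta_a$ is the positive root of $q$. So $\Phi_a$ is nondecreasing and $\Phi_a(0)=0$. We read $(1-1/0)^+$ as $0$.

\begin{lemma}[Local inequalities]
\label{lem:local}
The following hold.
\begin{enumerate}
\item $(1-1/z)^+\le\Phi_0(z)$ for all $z\ge0$.
\item Let $a=\frac1{n-1}$, and let $\rho_1,\dots,\rho_{n-1}\ge0$ have sum $\sigma\le\min\{1,\rho\}$. Then
\[
\sum_j\rho_j\Big(1-\frac1{\rho-\rho_j}\Big)^+\le\Phi_a(\rho).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $\theta\in[0,\frac12]$, the AM--GM inequality gives $(1-1/z)^+\le1-2\theta+\theta^2z$. This is Item~1. For Item~2, take $\theta\in[0,\theta_a]$ and use $\sum_j\rho_j^2\ge a\sigma^2$. The sum is at most
\[
\sigma(1-2\theta+\theta^2\rho)-a\theta^2\sigma^2=\sigma q(\theta)+\theta^2\big(\sigma\rho+a\sigma(1-\sigma)\big)\le q(\theta)+\theta^2\rho,
\]
where the last step uses $q(\theta)\ge0$, $\sigma\le1$ and $a\sigma\le\rho$.
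\end{proof}

For $\theta\in[0,\theta_a]$, let
\[
D(\theta):=\exp\Big(-\int_0^\theta\frac{2y\dd y}{q(y)+y^2}\Big),\qquad\lambda_a:=1-D(\theta_a),\qquad\eps(a):=\theta_a^2D(\theta_a).
\]
The equation $b=1-D(\theta)$ defines a continuous increasing function $\theta(b)$ from $[0,\lambda_a]$ onto $[0,\theta_a]$. On $(0,\lambda_a]$ it satisfies $2(1-b)\theta\theta'=q(\theta)+\theta^2$. Put $V(b):=(1-b)\theta(b)^2$ on $[0,\lambda_a]$. For $b>\lambda_a$, put $\theta(b):=\theta_a$ and $V(b):=\eps(a)$. Then, for all $b>0$,
\begin{equation}
\label{eq:V}
V'(b)=q(\theta(b)),\qquad(1-b)^+\,\theta(b)^2\le V(b)\le\eps(a).
\end{equation}

\begin{lemma}[Certificate]
\label{lem:cert}
Let $\gamma\ge0$, and let $X:(\gamma,\infty)\to(0,1]$ be nondecreasing and locally Lipschitz. For every $M\ge0$,
\[
\int_\gamma^\infty X(t)\,\Phi_a\Big((M-t)^+\frac{X'(t)}{X(t)}\Big)\dd t\le\eps(a)\,M.
\]
\end{lemma}

\begin{proof}
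Assume $M>0$, and let $V_M(t)=M\,V(t/M)$. Choose $\theta=\theta(t/M)$ in the definition of $\Phi_a$. By \eqref{eq:V}, the integrand is at most $XV_M'+V_MX'=(XV_M)'$. Since $0\le XV_M\le\eps(a)M$, the lemma follows.
\end{proof}

\begin{lemma}[The constants]
\label{lem:const}
The function $\eps(a)$ is continuous and strictly decreasing. It satisfies $\eps(0)=1/e^2$ and $\eps(\frac1{n-1})=\eps_n$.
\end{lemma}

\begin{proof}
Continuity is clear. The function $\theta^2D(\theta)$ increases on $[0,\theta_a]$, because its logarithmic derivative has the sign of $q$. Raising $a$ lowers $\theta_a$, and it strictly lowers $D(\theta)$ at each $\theta>0$. So $\eps(a)$ is strictly decreasing.

For $a=0$ we get $D(\frac12)=4/e^2$. For $a=1$ we get $D(\theta)=e^\theta\sqrt{1-2\theta}$, with $\theta_1=\sqrt2-1$ and $1-2\theta_1=\theta_1^2$. These give $1/e^2$ and $\eps_2$. For $0<a<1$, let $c=\sqrt a$ and $\omega=\sqrt{1+a}+c$. Partial fractions give
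\[
\ln D(\theta)=\frac{\ln(1-(1+c)\theta)}{c(1+c)}-\frac{\ln(1-(1-c)\theta)}{c(1-c)}.
\]
Since $1-(1\pm c)\theta_a=\theta_a\omega^{\mp1}$, we obtain $\ln\eps(a)=\frac{2a}{1-a}\big(\ln(1/\theta_a)-a^{-3/2}\ln\omega\big)$. At $a=\frac1{n-1}$ this is $\ln\eps_n$.
\end{proof}

\section{Lower Bound Analysis}
\label{sec:lower}

We prove three welfare guarantees: $1-\eps_n$ for one item, and then $1-1/e^2$ and $1-6/k$ for $k$ units.

\subsection{One item and \texorpdfstring{$n$}{n} bidders}
\label{sub:n}

\begin{lemma}[$n$ bidders]
\label{lem:n}
If $k=1$, then $\Loss\le\eps_n\cdot\OPT$.
\end{lemma}

\begin{proof}
Let $a=\frac1{n-1}$. By Lemma~\ref{lem:convex}, the rates $r_j:=B_j'/B_j$ and $r:=\sum_jr_j=F'/F$ exist almost everywhere on $(\gamma,\infty)$. Let $\varphi_j(t):=t+1/(r(t)-r_j(t))$. The first-order condition says that, almost surely, $v_j=\varphi_j(b_j)$ whenever $b_j>\gamma$.

Nothing is lost when $T=\gamma$. Indeed, by Lemma~\ref{lem:basic} the winner then has value at least $\gamma$ and every loser has value at most $\gamma$. Bidder $j$ wins with a bid $t>\gamma$ with density $r_j(t)F(t)$. Given this event, the other values are distributed as $(v_l^t)_{l\ne j}$. With $M_t:=\max_lv_l^t$, we get
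\begin{equation}
\label{eq:loss1}
\Loss\le\int_\gamma^\infty F(t)\;\E\Big[\sum_jr_j(t)\big(M_t-\varphi_j(t)\big)^+\Big]\dd t.
\end{equation}

Fix $t$ at which all rates exist. The sum vanishes if $M_t\le t$. Otherwise, let $i$ attain $M_t$, so that some pair $(M_t,b)$ with $\gamma\le b<t$ is typical for $i$. The function $t'\mapsto(M_t-t')F_i(t')$ is maximized at $b$, and it is quasiconcave by Lemma~\ref{lem:convex}. So it is nonincreasing on $[b,M_t)$, which gives
\[
(M_t-t)\big(r(t)-r_i(t)\big)\le1.
\]
Thus the term $j=i$ in \eqref{eq:loss1} vanishes. Put $\rho_j=(M_t-t)r_j$ and $\rho=(M_t-t)r$, so that $\sum_{j\ne i}\rho_j\le\min\{1,\rho\}$. By Lemma~\ref{lem:local},
\[
\sum_jr_j(M_t-\varphi_j)^+=\sum_{j\ne i}\rho_j\Big(1-\frac1{\rho-\rho_j}\Big)^+\le\Phi_a(\rho)\le\Phi_a\big((v_{(1)}-t)^+r\big).
\]
The last step uses $M_t\le v_{(1)}$ (Lemma~\ref{lem:resample}). Substitute this into \eqref{eq:loss1} and exchange the integral with the expectation. Lemma~\ref{lem:cert}, with $X=F$ and $M=v_{(1)}$, gives $\Loss\le\eps_n\E[v_{(1)}]$.
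\end{proof}

\subsection{Any number of units}
\label{sub:k}

Let $O$ be the set of bidders with the $k$ highest values, with ties broken by index. Define $O^t$ in the same way from $v^t$. The number of losers in $O$ equals the number of winners outside $O$, and each winner has value at least $\psi(T)$ by Lemma~\ref{lem:winners}. A loser $i$ with $v_i>\gamma$ has $b_i<\tau_i=T$, and a loser with $v_i\le\gamma$ has $v_i\le\psi(T)$. Therefore
\begin{equation}
\label{eq:lossk}
\Loss\le\sum_i\E\Big[\one[v_i>\gamma,\ i\in O,\ \tau_i>b_i]\,\big(v_i-\psi(\tau_i)\big)^+\Big].
\end{equation}

\begin{lemma}[$k$ units]
\label{lem:k}
For every $k$, $\Loss\le\OPT/e^2$.
\end{lemma}

\begin{proof}
Condition on a typical pair $(v_i,b_i)=(v,b)$ with $v>\gamma$. Let $\pi_i(v,t)$ be the probability that $i$ is among the $k$ highest in the profile $(v,v_{-i}^t)$. By Lemma~\ref{lem:resample}, it is nonincreasing in $t$.

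If $i\in O$, then $i$ is among the $k$ highest in $(v,v_{-i}^t)$, since resampling only lowers values. For a Borel set $A\subseteq[t,\infty)$, the event $\tau_i\in A$ depends only on the truncated bids, so it is independent of $v_{-i}^t$. Hence
\[
\Pr[i\in O,\ \tau_i\in A]\le\pi_i(v,t)\Pr[\tau_i\in A].
\]
This holds for every $t>\gamma$. So the measure on the left has density at most $\pi_i(v,t-)$ with respect to $\mathrm dF_i(t)$. The function $h(t):=\pi_i(v,t-)(v-\psi(t))^+$ is nonincreasing and vanishes for $t\ge v$. The contribution of $(v,b)$ to \eqref{eq:lossk} is at most
\begin{align}
\int_{(b,\infty)}h\dd F_i
&\le\int_b^vh(t)\,\overline{F_i}'(t)\dd t\tag{K1}\\
&\le\int_b^v\overline{F_i}(t)\,\pi_i(v,t)\,\frac{(v-\psi(t))^+}{v-t}\dd t\tag{K2}\\
&\le\int_b^\infty\overline{F_i}(t)\,\pi_i(v,t)\,\Phi_0\big((v-t)^+\bar r(t)\big)\dd t.\tag{K3}
\end{align}
(K1): Apply \eqref{eq:compare}, using $\overline{F_i}(b)=F_i(b)$ from Lemma~\ref{lem:iron}.\\
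(K2): By Lemma~\ref{lem:iron}, $(v-t)\overline{F_i}(t)$ is nonincreasing on $[b,v)$. Also $\pi_i(v,t-)=\pi_i(v,t)$ for almost every $t$.\\
(K3): Apply Item~1 of Lemma~\ref{lem:local} with $z=(v-t)\bar r(t)$.

\medskip
Now average over $(v_i,b_i)$ and sum over $i$. Given $b_i<t$, the value $v_i$ has the law of $v_i^t$. So
\[
\Loss\le\int_\gamma^\infty\sum_iB_i(t-)\,\overline{F_i}(t)\;\E\Big[\one[i\in O^t]\,\Phi_0\big((v_i^t-t)^+\bar r(t)\big)\Big]\dd t.
\]
Whenever the $i$-th expectation is nonzero, Lemma~\ref{lem:dom} gives $B_i(t-)\overline{F_i}(t)\le\overline F(t)$. The $j$-th highest entry of $v^t$ is at most $v_{(j)}$. Therefore
\[
\Loss\le\sum_{j=1}^k\E\int_\gamma^\infty\overline F(t)\,\Phi_0\big((v_{(j)}-t)^+\bar r(t)\big)\dd t\le\frac1{e^2}\sum_{j=1}^k\E[v_{(j)}],
\]
by Lemma~\ref{lem:cert} with $X=\overline F$.
\end{proof}

\subsection{The rate of convergence}
\label{sub:rate}

We now drop the condition $i\in O$ from \eqref{eq:lossk}. This gives
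\begin{equation}
\label{eq:lossA}
\Loss\le\sum_i\E\big[\one[v_i>\gamma]\,A_i(v_i,b_i)\big],\qquad A_i(v,b):=\int_{(b,\infty)}(v-\psi)^+\dd F_i.
\end{equation}
Note that $A_i(v,b)=0$ if $F_i(b)=1$. Define the odds of losing, $\xi_i:=1/F_i-1$ and $\xi:=1/F-1$. Where $0<F_i<1$, define their relative gap
\[
y_i:=1-\frac{\xi_i}{\xi}=\frac{F_i-F}{F_i(1-F)}\in[0,1].
\]

\begin{lemma}[One bidder]
\label{lem:one}
If $(v,b)$ is typical for $i$, with $v>\gamma$ and $F_i(b)<1$, then
\[
A_i(v,b)\le2\,y_i(b)\int_b^\lambda\frac{\xi_i(t)}{\xi_i(b)}\dd t.
\]
\end{lemma}

\begin{proof}
Let $u=u_i(v)$. Optimality gives $F_i(t)\le u/(v-t)$ for $t<v$, with equality at $b$. Apply \eqref{eq:compare} to the function that equals $u/(v-t)$ on $[b,v-u]$ and $1$ afterwards. Let $(b,t_1)$ be the initial part of $(b,v-u)$ on which $\psi<v$. We may assume that it is nonempty, since otherwise $A_i(v,b)=0$. With $\alpha(t)=1/(v-t)$, we have $\bar r>\alpha$ on $(b,t_1)$ and
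\[
A_i(v,b)\le\int_b^{t_1}\frac{u\,(v-\psi(t))}{(v-t)^2}\dd t=u\int_b^{t_1}\Big(\alpha-\frac{\alpha^2}{\bar r}\Big)\dd t\le u\,\frac{\ell d}{\ell+d}.
\]
Here $\ell:=\int_b^{t_1}\alpha$ and $d:=\int_b^{t_1}(\bar r-\alpha)$, and the last step is the Cauchy--Schwarz inequality. Since $t_1\le v-u$, and since $(v-t_1)\overline F(t_1)\le u_F(v)\le u$, we have
\[
\ell\le\ln\frac1{F_i(b)},\qquad d=\ln\frac{(v-t_1)\overline F(t_1)}{(v-b)\overline F(b)}\le\ln\frac{F_i(b)}{F(b)}.
\]
The expression $\ell d/(\ell+d)$ is increasing in both variables. Evaluating $\xi_i$ and $\xi$ at $b$, we get
\[
A_i(v,b)\le u\ln(1+\xi_i)\Big(1-\frac{\ln(1+\xi_i)}{\ln(1+\xi)}\Big)\le u\,\xi_i(b)\,y_i(b).
\]
The last step holds because $\ln(1+x)/x$ is decreasing and at most $1$.

Finally, optimality says that $\xi_i(t)\ge\xi_i(b)-(t-b)/u$ for $t\ge b$. Also $\xi_i\ge0$, and $\xi_i$ vanishes from $\lambda$ on. Hence $\int_b^\lambda\xi_i\ge u\,\xi_i(b)^2/2$, and the lemma follows.
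\end{proof}

\begin{lemma}[Counting]
\label{lem:count}
For every $t$,
\[
\sum_{i\,:\,F_i(t)<1}\E\Big[\one[v_i>\gamma,\ b_i\le t]\;y_i(b_i)\,\frac{\xi_i(t)}{\xi_i(b_i)}\Big]\le3.
\]
\end{lemma}

\begin{proof}
\textbf{The atomless case.} Suppose first that no $B_l$ has an atom. In this case we use only that the bids are independent and that $F_i(b_i)>0$ when $v_i>\gamma$.

Where $0<F_l<1$, we have $m(N_{-l})>0$, and we set $s_l:=s(N_{-l})$. Elsewhere we set $s_l:=0$. Writing $L,m,R$ for $N_{-l}$, equation \eqref{eq:FFi} gives
\[
y_l=\frac{(1-B_l)\,m}{(L+m)\big(R+(1-B_l)\,m\big)}\le s_l.
\]
Let $Y(b):=\sum_l\int_b^ts_l\dd B_l$. This function is continuous and nonincreasing in $b$.

Fix $i$ and $b\le t$ with $0<F_i(b)\le F_i(t)<1$. The function $F_i$ is multilinear in the $B_l$, so $\mathrm dF_i=\sum_{l\ne i}m(N_{-i,l})\dd B_l$. On $[b,t]$ we have $m(N_{-i,l})>0$, together with $F_i\le\Pr[N_{-i,l}\le k-1]$ and $1-F_i\le\Pr[N_{-i,l}\ge k-1]$. Hence
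\[
-\mathrm d\ln\xi_i=\frac{\mathrm dF_i}{F_i(1-F_i)}\ge\sum_{l\ne i}s(N_{-i,l})\dd B_l\ge\frac12\sum_{l\ne i}s_l\dd B_l.
\]
The last step is Item~2 of Lemma~\ref{lem:bern}, because $N_{-l}$ is $N_{-i,l}$ plus a Bernoulli variable. The missing term $l=i$ contributes at most $1$ to $Y(b)$. So $\xi_i(t)/\xi_i(b)\le\min\{1,e^{(1-Y(b))/2}\}$, and the sum in the lemma is at most
\[
\sum_i\int_{b\le t}\min\big\{1,e^{(1-Y(b))/2}\big\}\,s_i(b)\dd B_i(b)\le\int_0^\infty\min\big\{1,e^{(1-x)/2}\big\}\dd x=3.
\]

\step{The general case.} Stretch each point that is an atom of some $B_l$ into an interval, with summable lengths, and shift the rest of the line accordingly. A bidder who bids at such a point gets an independent uniform \emph{score} in that interval. The score lies in the upper half if the bidder's value exceeds $\gamma$, and in the lower half otherwise. Any other bid is its own shifted score. The scores $\tilde b_l$ are independent and atomless, and a higher bid has a higher score. Mark with a tilde the functions computed from the scores.

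Suppose that $v_i>\gamma$ and $\tau_i\le b_i$, so that $i$ wins and at most $k-1$ bids exceed $b_i$. A bidder $l$ with a higher score either bids more than $b_i$, or bids $b_i$ and has $v_l>\gamma$. By Lemma~\ref{lem:basic}, almost surely $l$ wins in both cases. So at most $k-1$ bidders have a higher score than $i$.

It follows that $\tilde F_i(\tilde b_i)=F_i(b_i)$ almost surely on the event $v_i>\gamma$. Also $\tilde F(\tilde b_i)\le F(b_i)$, so $\tilde y_i(\tilde b_i)\ge y_i(b_i)$. Let $\tilde t$ be the largest point corresponding to $t$. Then $\tilde\xi_i(\tilde t)=\xi_i(t)$, and $b_i\le t$ exactly when $\tilde b_i\le\tilde t$. The atomless case, applied to the scores at $\tilde t$, gives the claim.
\end{proof}

\begin{lemma}[Large supply]
\label{lem:rate}
$\Loss\le6\lambda\le6\,\E[v_{(k)}]\le6\cdot\OPT/k$.
\end{lemma}

\begin{proof}
Insert Lemma~\ref{lem:one} into \eqref{eq:lossA}, exchange the integral with the expectation, and apply Lemma~\ref{lem:count} at each $t\in[0,\lambda)$. This gives $\Loss\le6\lambda$. Lemma~\ref{lem:winners} gives the second inequality, and the third is clear.
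\end{proof}

Lemma~\ref{lem:n} is the lower-bound part of Theorem~\ref{thm:n}. Lemmas~\ref{lem:k} and \ref{lem:rate} give the lower bound and the additive bound of Theorem~\ref{thm:k}.

\section{Upper Bound Analysis}
\label{sec:upper}

For each instance we describe the bid distributions and the values, check the equilibrium conditions, and compute the loss.

\subsection{One item and \texorpdfstring{$n$}{n} bidders}

The instance is chosen so that every inequality in the proof of Lemma~\ref{lem:n} is tight. Its formal limit at $a=0$ is the worst case of \cite{JL23a}.

\begin{example}[Worst-case instance]
\label{exp:n}
Let $a=\frac1{n-1}$, and take $\lambda=\lambda_a$ and $\theta(b)$ from Section~\ref{sec:cert}. All bids lie in $[0,\lambda]$, and ties favor bidder $1$.
\begin{itemize}
\item Bidder $1$ has value $1$ and bid CDF $B_1(b)=\exp\big(-\int_b^\lambda\frac{1/\theta(t)+a-1}{1-t}\dd t\big)$.
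\item Each bidder $j\ge2$ has bid CDF $B_j(b)=\big(\frac{1-\lambda}{1-b}\big)^a$, and bids $b$ exactly when his value is $\varphi(b):=b+(1-b)\theta(b)$.
\end{itemize}
\end{example}

The integrand in $B_1$ is positive because $\theta\le\frac12$. It is integrable because $\theta(t)^2\sim t$ as $t\to0$. The function $\varphi=1-(1-b)(1-\theta)$ is strictly increasing, with $\varphi(0)=0$ and $\varphi<1$. So the instance is well defined and $\OPT=1$.

\begin{lemma}[Tightness]
\label{lem:tight}
Example~\ref{exp:n} is an equilibrium, and $\Loss=\eps_n$.
\end{lemma}

\begin{proof}
Bidder $1$ wins with probability $\frac{1-\lambda}{1-b}$ at every bid $b\in[0,\lambda]$. All these bids earn $1-\lambda$, and higher bids earn less. For $j\ge2$ and $b\in(0,\lambda)$,
\[
\frac{F_j'}{F_j}=\frac{(1/\theta+a-1)+(n-2)a}{1-b}=\frac1{(1-b)\theta}=\frac1{\varphi(b)-b}.
\]
So the derivative of $(v-b)F_j(b)$ has the sign of $v-\varphi(b)$. Also $F_j=1$ above $\lambda$, and $x_j\le F_j$ with equality at positive bids. Hence the prescribed bids are optimal.

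The weak bidders together win at $b>0$ with density $F(b)/(1-b)$, and then the loss is $(1-b)(1-\theta)$. Moreover $F'/F=(1/\theta+a)/(1-b)$, so \eqref{eq:V} gives
\[
(FV)'=F\cdot\big(q(\theta)+\theta+a\theta^2\big)=F\cdot(1-\theta).
\]
Therefore $\Loss=\int_0^\lambda F\cdot(1-\theta)\dd b=F(\lambda)V(\lambda)-F(0)V(0)=\eps_n$.
\end{proof}

Lemmas~\ref{lem:const}, \ref{lem:n} and \ref{lem:tight} prove Theorem~\ref{thm:n}.

\begin{remark}[Tie-breaking]
The value $1-\eps_n$ is the $\PoA$ under every fixed tie-breaking rule. Add $\delta\in(0,1)$ to all values and bids in Example~\ref{exp:n}. Then let each weak bidder of value $\delta$ draw his bid from the CDF $(b/\delta)^a$ on $[0,\delta]$. Bidder $1$ does not move below $\delta$, since $(1+\delta-b)\,b$ increases there, and the weak bidders cannot win below $\delta$. This is an equilibrium in which ties have probability zero, and its ratio is $1-\eps_n/(1+\delta)$.
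\end{remark}

\subsection{Any number of units}

The next instance generalizes Example~\ref{exp:intro}.

\begin{example}[$k$ units]
\label{exp:k}
Let $n=k+1$, and let $H(b)=1-\big(\frac{1-3b}{1-b}\big)^{1/k}$ on $[0,\frac13]$. There are $k$ strong bidders, who have value $1$ and bid according to $H$. With probability $\frac23$, the remaining weak bidder has value $0$ and bids $0$. Otherwise his bid $b$ follows $H$ and his value is $2b-b^2$.
\end{example}

\begin{lemma}[Loss with $k$ units]
\label{lem:kinst}
Example~\ref{exp:k} is an equilibrium with $\OPT=k$ and $\Loss\ge\frac{4k}{27(k+1)}$.
\end{lemma}

\begin{proof}
Only the lowest bid loses. A strong bidder has $F_i(b)=1-\frac13\cdot\frac{1-3b}{1-b}=\frac2{3(1-b)}$ on $[0,\frac13]$. Every bid in $(0,\frac13]$ earns her $\frac23$, and no bid earns more. The weak bidder wins with probability $\frac{2b}{1-b}$, whose logarithmic derivative is $\frac1{b(1-b)}$. So at value $v$, the derivative of his utility has the sign of $v-(2b-b^2)$. Since $2b-b^2$ is increasing, his bids are optimal.

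His value is at most $\frac59$, so $\OPT=k$. By symmetry he wins with probability $\frac13\cdot\frac k{k+1}$, and then at least $\frac49$ is lost.
\end{proof}

This completes the proof of Theorem~\ref{thm:k}.

\subsection{Matroids}

In a matroid auction, the seller scans the bids in decreasing order and accepts each bidder who keeps the set of winners independent. The winners pay their bids. Lemma~\ref{lem:winners} breaks down in this setting, because a winner can face competition that the bidder he displaces does not face.

\begin{proof}[Proof of Proposition~\ref{prop:matroid}]
The independent sets are the subsets of $\{1,2,3,4\}$ of size at most two, except $\{3,4\}$. Ties favor the lower index. Let $p=\sqrt2-1$ and $G(b)=\frac{1-p}{1-b}$ on $[0,p]$.
\begin{itemize}
\item Bidder $1$ has value $1$ and bid CDF $G$.
\item Bidder $2$ also has bid CDF $G$. His value is $0$ when he bids $0$, which has probability $1-p$, and it is $1$ otherwise.
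\item Bidders $3$ and $4$ have value $p$ and bid $p$.
\end{itemize}
Bidders $3$ and $4$ block each other at any lower bid, so they cannot earn a positive utility. Below the price $p$, bidders $1$ and $2$ compete for the one remaining place. At value $1$, each of them earns $1-p$ from every bid in $(0,p)$, bidder $1$ earns the same from the bid $0$, and no bid earns more. So this is an equilibrium.

Almost surely the winners are bidder $3$ and one bidder of value $1$, so $\FPA=1+p$. The optimum serves bidders $1$ and $2$ when both have value $1$, so $\OPT=1+p+(1-p)p$. The ratio is $\frac{1+p}{1+2p-p^2}=\frac{2+\sqrt2}4$.
\end{proof}

\end{document}
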